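# The asymptotic representation growth of arithmetic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be an arithmetic group with the congruence subgroup property. We prove that the number of irreducible representations of $\Gamma$ of dimension at most $x$ is asymptotic to $c\,x^\alpha(\log x)^{\beta-1}$. This was known only in types $A_1$ and $A_2$. It has been asked whether the representation zeta function of $\Gamma$ always continues meromorphically past its abscissa, as it does for nilpotent groups. We show that it does not. For a set of $n$ of positive lower density, the zeta function of $\mathrm{SL}_n(\mathbb Z)$ has a branch point at its abscissa, and $\beta$ is irrational. We also prove that this abscissa lies between $1/4$ and $1/2+O(1/n)$.

## 1. Introduction

Let $K$ be a number field and $S$ a finite set of places containing the archimedean ones. Let $G$ be a connected, simply connected, absolutely almost simple $K$-group. Let $\Gamma\le G(K)$ be an infinite group commensurable with $G(O_S)$. We assume the *congruence subgroup property*, in the weak sense that the congruence kernel is finite. The basic example is $\mathrm{SL}_n(\mathbb Z)$ with $n\ge3$.

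Let $r_j(\Gamma)$ be the number of irreducible complex representations of $\Gamma$ of dimension $j$. Put
$$N_\Gamma(x)=\sum_{j\le x}r_j(\Gamma),\qquad \zeta_\Gamma(s)=\sum_{j\ge1} r_j(\Gamma)j^{-s}.$$

### Previous results

For finitely generated nilpotent groups, with representations counted up to twisting, Dung and Voll [DV] proved that the zeta function continues meromorphically past its abscissa of convergence. They deduced an asymptotic formula with an integral power of the logarithm.

The corresponding questions for arithmetic groups are raised in [Vo, Problem 4.10], [AKOV2, §1.2] and [DV, §1.3.2]. The following was known.

* The abscissa $\alpha$ of $\zeta_\Gamma$ is finite (Lubotzky–Martin [LM]) and rational (Avni [Av]). It depends only on the root system (Avni–Klopsch–Onn–Voll [AKOV2]). This work gives $N_\Gamma(x)=x^{\alpha+o(1)}$.
* Meromorphic continuation and an asymptotic formula were known in types $A_1$ and $A_2$. See [LL], [AKOV3] and Blomer–Voll [BV].
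* Larsen and Lubotzky [LL] bounded $\alpha$ away from zero, by $1/15$ uniformly in all types. For $\mathrm{SL}_n(\mathbb Z)$, Aizenbud and Avni [AA] proved $\alpha\le22$, and Budur [Bu] proved $\alpha\le 2$.

### New results

Let $\mathfrak g$ be the Lie algebra of $G$. An element $\xi\in\mathfrak g^*((t))/\mathfrak g^*[[t]]$ defines an alternating form $\operatorname{Res}\xi([x,y])$ on $\mathfrak g[[t]]$, of finite rank $2b(\xi)$. Let $X_b$ be the variety of all $\xi$ with $b(\xi)=b$.

**Theorem A.** *The abscissa of convergence of $\zeta_\Gamma$ is*
$$\alpha=\max_{b\ge1}\frac{\dim X_b+1}{b}-2. \tag{1}$$
*For $\operatorname{Re}s>\alpha$ we have*
$$\zeta_\Gamma(s)=A(s)\,(s-\alpha)^{-B(s)},\qquad B(s)=\sum_j c_j\nu_j^{\,s}.$$
*Here the sum is finite and nonempty, $c_j,\nu_j\in\mathbb Q_{>0}$, the function $A$ is holomorphic on a neighbourhood of $\{\operatorname{Re}s\ge\alpha\}$, and $A(\alpha)>0$. With $\beta=B(\alpha)$, there is $c>0$ such that*
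$$N_\Gamma(x)\sim c\,x^\alpha(\log x)^{\beta-1}\qquad(x\to\infty).$$

The variable exponent $B(s)$ really occurs, so the question on meromorphic continuation has a negative answer.

**Theorem B.** *There is a set of integers $n$ of positive lower density for which $\Gamma=\mathrm{SL}_n(\mathbb Z)$ has the following properties. The function $\zeta_\Gamma$ has no meromorphic continuation to any neighbourhood of $\alpha$, and the exponent $\beta$ is irrational.*

Write $\alpha_n$ for the number (1) when $G=\mathrm{SL}_n$.

**Theorem C.** *For $n\ge2$,*
$$\frac14<\frac{\lfloor n^2/4\rfloor+1}{n^2-1}\le\alpha_n\le\frac12+\frac1n+\frac1{n-1}.$$
*For every prime $p$, the abscissa of $\mathrm{SL}_n(\mathbb Z_p)$ lies between $\lfloor n^2/4\rfloor/(n^2-1)$ and $1/2+1/n$.*

We do not evaluate $\alpha_n$ exactly, and we do not know whether Theorem B holds for all large $n$.

### Method

Earlier general results determine the Euler factors up to bounded multiplicative errors, which hides $\beta$. We obtain their exact leading terms. In §2 we show that only a fixed congruence level matters. In §3 we count the characters of algebraic groups over finite fields to leading order. Theorem A follows in §4. Theorems C and B are proved in §5 and §6.

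The reduction along unipotent radicals follows ideas of Duflo [Du] and Avni [Av]. The comparison of mixed and equal characteristic follows Hadas [Ha]. A branch singularity occurs in type $A_1$ in [BV, Theorem 1.6], but to the left of the abscissa.

## 2. Reduction to a fixed level

Let $d=\dim G$ and let $h$ be the Coxeter number. Fix an integral model of $G$ and a basis $(e_i)$ of $\mathfrak g$. For a finite place $v$, let $k=O_v/\mathfrak p$ be the residue field, of size $q$ and characteristic $p$.

Consider the principal sub-Pfaffians of the matrix $(\xi([e_i,e_j]))$, including the empty Pfaffian $1$. Over a nonarchimedean field, let $P(\xi)$ be their largest absolute value. By the elementary divisor theorem, $P(\xi)^2$ is the largest absolute value of a minor.

Over a Laurent series field, $b(\xi)$ is the largest pole order of a sub-Pfaffian. Since $\mathfrak g$ is perfect, $b(\xi)$ is at least the pole order of $\xi$. Hence $X_b$ is of finite type.

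Until §4, $\alpha$ denotes the right side of (1), read as a supremum. Put
$$\lambda=\sup_{b\ge1}\frac{\dim X_b}{b}-2,\qquad I_v(s)=\int_{\mathfrak g^*(K_v)}P(\xi)^{-2-s}\,d\xi .$$

By Hironaka's theorem, $\mathfrak g^*$ has a smooth projective compactification $Y$ over $K$ with the following properties. The boundary $\bigcup E_i$ is a strict normal crossings divisor, and the sub-Pfaffians generate an invertible sheaf $\mathcal O_Y(\sum b_iE_i)$. All $b_i$ are positive. Write $\operatorname{div}(d\xi)=-\sum(a_i+1)E_i$.

**Lemma 2.1.** *We have*
$$\lambda+2=\max_i\frac{a_i}{b_i},\qquad \alpha+2=\max_i\frac{a_i+1}{b_i}.$$
*Both suprema are attained, and $\alpha>\lambda\ge2/h$. For fixed $\sigma>\lambda$, the integrals $I_v(\sigma)$ are finite and bounded independently of $v$.*

*Proof.* Near a boundary point of the compact manifold $Y(K_v)$, the integrand is comparable to $\prod|y_i|^{b_i(2+\sigma)-a_i-1}$. So the integral converges if $2+\sigma>\max a_i/b_i$. For almost all $v$, integration over residue discs gives Denef's formula [De]:
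$$I_v(\sigma)=q^{-d}\sum_{y\in Y(k)}\ \prod_{E_i\ni y}\frac{(q-1)\,q^{a_i-b_i(2+\sigma)}}{1-q^{a_i-b_i(2+\sigma)}}.$$
This is bounded in $v$.

The same formula computes the integral over $k'((t))$ for every finite extension $k'/k$. That integral equals $\sum_b|X_b(k')|\,|k'|^{-b(2+\sigma)}$. Comparing coefficients and using the Lang–Weil estimates gives
$$\dim X_b=\max\Big\{\sum m_ia_i:\ m_i\in\mathbb Z_{\ge0},\ \sum m_ib_i=b,\ \bigcap_{m_i>0}E_i\neq\emptyset\Big\}.$$
The formulas for $\lambda$ and $\alpha$ follow. Finally, the regular elements of $t^{-1}\mathfrak g^*$ give $\lambda\ge2/h$. ∎

**Lemma 2.2.** *Every compact open subgroup of $G(K_v)$ has the same abscissa of convergence as $I_v$. Moreover, there is $\delta>0$ such that, for every sufficiently large fixed $m$ and almost all $v$,*
$$\zeta_{G(O_v)}(s)=\zeta_{G(O_v/\mathfrak p^m)}(s)+O(q^{-2})\qquad(\operatorname{Re}s\ge\alpha-\delta).$$

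*Proof.* Let $G^l$ be the $l$-th principal congruence subgroup. The orbit method ([Ja], [AKOV1, §§2–3]) applies to $G^l$ for large $l$, and it applies with $l=1$ for almost all $v$. It matches irreducible characters with coadjoint orbits $\Omega$ in the Pontryagin dual of $\mathfrak p^l\mathfrak g(O_v)$. The degree is $|\Omega|^{1/2}$, and $|\Omega|$ is the index of the radical of the associated alternating form.

Let $\pi$ be a uniformizer and $\psi$ an additive character of conductor $O_v$. Write the elements of the dual as $x\mapsto\psi(\pi^{-2l}\xi(x))$. The degree attached to $\xi$ is then $P(\xi)$, so $\zeta_{G^l}=q^{ld}I_v$. The abscissa is a commensurability invariant [LM], which proves the first claim.

Now take $l=1$. A character that is nontrivial on $G^m$ has degree $P(\xi)\ge|\xi|\ge q^{m-1}$. It lies under at most $|G(k)|$ irreducible characters of $G(O_v)$, all of at least that degree. Choose $\delta$ with $\alpha-2\delta>\lambda$. The error in the lemma is at most
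$$|G(k)|\,q^{-(m-1)\delta}\,q^d\,I_v(\alpha-2\delta),$$
which is $O(q^{-2})$ for large $m$. ∎

## 3. Characters of algebraic groups over finite fields

### 3.1. Counting in families

We discard finitely many $v$ whenever convenient. Implied constants are independent of $v$ and of parameters. A set is *definable* if it is given in $k$ by a formula, independent of $v$, in the language of rings with constants from $O_K$. We use two theorems.

* (Chatzidakis–van den Dries–Macintyre [CDM].) Given a definable family of sets, the parameter set has a finite definable partition on each piece of which the cardinality is either $0$ or $\mu q^a(1+O(q^{-1/2}))$. Here $\mu\in\mathbb Q_{>0}$ and $a\in\mathbb Z$ depend only on the piece. We call any function of this form *tame*.
* (Ax; see [FJ, Chapter 20].) For almost all $v$, the truth of a given sentence in $k$ depends only on the Frobenius class of $v$ in a fixed finite Galois extension of $K$.

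Consider a family of functions of $s$, indexed by $v$ and by a definable parameter. Call it *admissible* if there are $\varepsilon,\delta>0$ and a finite definable partition such that on each piece the function is either zero or
$$\sum_jc_j\nu_j^{\,s}\,q^{e-l_j(s-\alpha)}+O(q^{e-\varepsilon}).$$
The sum is finite and nonempty, with $c_j,\nu_j\in\mathbb Q_{>0}$, $l_j\in\mathbb Z$ and $e\in\mathbb Q$ depending only on the piece. The estimate is required to be uniform on compact subsets of the strip $|\operatorname{Re}s-\alpha|<\delta$.

If $f$ and $g$ are positive and tame, then $fg^{-s}$ is admissible. After shrinking $\varepsilon$ and $\delta$, sums and products of admissible families are admissible. By [CDM], so are their sums over definable sets of parameters.

A *family of algebraic groups* is a smooth affine group scheme over a base of finite type over $O_K$. Its members are the fibres at $k$-points.

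We shall form stabilizers, unipotent radicals, Levi complements, simply connected covers and varieties of tori. Each construction is first made in characteristic zero, at the generic point of a subvariety of the base, and is then spread out. By noetherian induction, the results are families over a finite stratification of the base. Smoothness, dimensions, numbers of components and semidirect decompositions persist in the fibres. In particular, the unipotent groups that occur are connected, and the sets counted below are definable.

We also use the Frobenius–Mednykh formula. For a finite group $D$ and $g\ge1$,
$$\zeta_D(2g-2)=|D|^{1-2g}\ \#\Big\{(x_i,y_i)\in D^{2g}:\ \prod_{i=1}^g[x_i,y_i]=1\Big\}. \tag{2}$$

### 3.2. Reductive groups

For a linear form $\eta$ on any Lie algebra, let $2b(\eta)$ be the rank of $\eta([\cdot,\cdot])$. For a Levi subgroup $L$ of a connected reductive group, put
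$$b_L=\tfrac12\operatorname{codim}L,\qquad e_L=\dim Z(L)-\alpha b_L .$$

Identify a reductive Lie algebra with its dual. Jordan decomposition and the finiteness of the number of nilpotent orbits give the following fact.

**(J)** Consider the elements $\eta$ with $b(\eta)=b$ whose semisimple part has centralizer conjugate to $L$. They form a set of dimension at most $2b+\dim Z(L)$, and $b\ge b_L$. For the semisimple elements, both inequalities are equalities.

**Lemma 3.1.** *Let $J$ be simply connected and absolutely almost simple over $k$, of bounded rank and with Coxeter number $h_J$. Let $J^*$ be its dual group. The nontrivial irreducible characters of $J(k)$ consist of:*

1. *one character of degree $|J^*(k):L(k)|_{p'}\asymp q^{b_L}$ for each class of semisimple $x\in J^*(k)$ whose centralizer $L$ is a proper Levi subgroup;*
2. *$O(q^{\dim Z(L)})$ characters of degree $\gg q^{b_L+1}$ for each type of proper Levi subgroup $L$;*
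3. *$O(1)$ characters of degree $\gg q^{h_J/2}$.*

*In item 1 there are $O(q^{\dim Z(L)})$ classes of each type, and $\asymp q^{\dim Z(L)}$ if $J$ is split. When $L$ is a torus, the character is an irreducible Deligne–Lusztig character.*

*Proof.* We use Lusztig's Jordan decomposition [GM, §2.6]. The characters fall into series of bounded size, indexed by semisimple classes $x$. The degrees in a series are $|J^*(k):C(x)(k)|_{p'}$ times the unipotent degrees of $C(x)(k)$, where $C(x)$ is the centralizer.

Let $L$ be the centralizer of the torus $Z(C(x))^\circ$. It is a Levi subgroup containing $C(x)$, and $O(q^{\dim Z(L)})$ classes give each type of $L$.

Suppose $L$ is proper. If $C(x)\neq L$, then $C(x)^\circ$ has fewer roots than $L$, and the series falls under item 2. If $C(x)=L$, the trivial unipotent character gives item 1. The other unipotent characters have degree $\gg q$ and give item 2.

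If $L=J^*$, we use the Landazuri–Seitz bounds [LS], which imply that every nontrivial degree is $\gg q^{h_J/2}$.

In the split case, generic elements of the centre of a split Levi subgroup give the lower bound on the number of classes. ∎

**Proposition 3.2.** *Let $R$ run through a family of reductive groups, not necessarily connected, with Lie algebra $\mathfrak r$. Then $\zeta_{R(k)}(s)$ is admissible, and*
$$\zeta_{R(k)}(\alpha)\ \asymp\sum_{\eta\in\mathfrak r^*(k)}q^{-(2+\alpha)b(\eta)}\ \asymp\sum_{\eta\ \mathrm{semisimple}}q^{-(2+\alpha)b(\eta)}.$$

*Proof.* Let $z=\dim Z(R^\circ)$. Let the geometric simple factors of $R^\circ$ have ranks $r_i$ and Coxeter numbers $h_i$. Put
$$e=z+\sum_i\max\{0,\ r_i(1-\alpha h_i/2)\}.$$

*Step 1: only extreme Levi subgroups matter.* Let $L$ be a Levi subgroup of the $i$-th factor, and let its simple factors have ranks $r_j'$ and Coxeter numbers $h_j'$. Then
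$$e_L=r_i(1-\alpha h_i/2)-\sum_jr_j'(1-\alpha h_j'/2).$$
This equals $0$ for the whole factor and $r_i(1-\alpha h_i/2)$ for a torus. In every other case $h_j'<h_i$, and so
$$e_L<\Big(r_i-\sum_j r_j'\Big)(1-\alpha h_i/2)\le\max\{0,\ r_i(1-\alpha h_i/2)\}. \tag{3}$$

By (J), both sums over $\eta$ are $O(q^e)$. This order is attained by the elements that are regular semisimple on the factors with $\alpha h_i<2$, zero on the other factors, and arbitrary on the centre.

*Step 2: principal characters.* Let $\widetilde R$ be the simply connected cover of the derived group of $R^\circ$. The group $R$ acts on $\widetilde R$. An overline denotes the image in $R(k)$.

Consider a decomposition $\widetilde R=M\times M'$ over $k$ and a maximal $k$-torus $T\subset M$. We allow $M=1$. Call a character $\theta$ of $T(k)$ *generic* if every $k$-automorphism of $M$ that preserves $(T,\theta)$ acts trivially on $T$.

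Only boundedly many automorphisms of $T$ arise from automorphisms of $M$. Each nontrivial one fixes a proportion $O(q^{-1})$ of the characters. So all but a proportion $O(q^{-1})$ of the $\theta$ are generic.

For generic $\theta$, let $\chi_\theta$ be the irreducible Deligne–Lusztig character of $M(k)$ attached to $(T,\theta)$, extended trivially over $M'(k)$. It has degree $|M(k):T(k)|_{p'}$. It determines $M$ and the $M(k)$-class of $(T,\theta)$ [GM, §2.2].

Call an irreducible character of $R(k)$ *principal* if its pullback to $\widetilde R(k)$ contains some $\chi_\theta$. Apply Lemma 3.1 and (3) to the simple factors of $\widetilde R(k)$, over their fields of definition. The characters of $\widetilde R(k)$ other than the $\chi_\theta$ contribute $O(q^{e-z-\varepsilon})$ to its zeta function near $\operatorname{Re}s=\alpha$. The image of $\widetilde R(k)$ has index $O(q^z)$ in $R(k)$. Hence the nonprincipal characters contribute $O(q^{e-\varepsilon})$ to $\zeta_{R(k)}$.

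*Step 3: parametrization.* Fix $(M,T)$. Let $C$ be the group of elements of $R(k)$ that act trivially on $T$, and put
$$D=C/\overline{M'(k)},\qquad I=\overline{M(k)}\,C.$$
The image of $T(k)$ is central in $D$. For generic $\theta$, the stabilizer of $\chi_\theta$ in $R(k)$ is $I$.

The group $C$ acts on $M$ through $T_{\rm ad}(k)$, where $T_{\rm ad}=T/Z(M)$. The group $M\rtimes T_{\rm ad}$ is connected reductive, with maximal torus $T\times T_{\rm ad}$. Its Deligne–Lusztig character attached to $\theta\otimes1$ extends $\chi_\theta$. On the central elements $(u^{-1},u)$, for $u\in T(k)$, it acts by the scalar $\theta(u)^{-1}$. Pull this character back to a character $\widetilde\chi_\theta$ of $M(k)\rtimes D$.

Multiplication $M(k)\rtimes D\to I/\overline{M'(k)}$ is surjective, with kernel $\{(u^{-1},u):u\in T(k)\}$. By Gallagher's theorem [Is, 6.17], the irreducible characters of $I$ over $\chi_\theta$ are therefore exactly the products $\widetilde\chi_\theta\otimes\tau$, where $\tau\in\operatorname{Irr}D$ and $T(k)$ acts on $\tau$ through $\theta$. Call such $\tau$ generic.

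By the Clifford correspondence, principal characters correspond to $R(k)$-orbits of triples $(M,T,\tau)$ with $\tau$ generic. The stabilizer of such a triple is $C$. So the principal characters contribute exactly
$$\sum_{(M,T)}\frac{\big(|R(k):I|\cdot|M(k):T(k)|_{p'}\big)^{-s}}{|R(k):C|}\ \sum_{\tau\ \mathrm{generic}}\tau(1)^{-s}. \tag{4}$$

*Step 4: counting.* We have $|D|\asymp q^{z+\dim T}$, and $O(q^z)$ characters $\tau$ lie over each $\theta$. So the inner sum in (4) is $\zeta_D(s)+O(|D|/q)$.

The image of $Z(R^\circ)^\circ(k)\times T(k)$ is abelian and has bounded index in $D$. Hence the character degrees of $D$ are at most some constant $l$. By Vandermonde inversion, the number of characters of each degree is a fixed rational linear combination of $\zeta_D(0),\zeta_D(2),\dots,\zeta_D(2l-2)$.

These values are at most $|D|$, and they are tame by (2), since the solutions can be counted in the definable group $C$. Thus, on each piece of a definable partition, $D$ has $(\mu_j+O(q^{-1/2}))|D|$ characters of degree $j$. The numbers $\mu_j$ are rational, nonnegative and not all zero.

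The other factors in (4) are tame, so (4) is admissible. There are boundedly many orbits of pairs $(M,T)$. At $s=\alpha$, one orbit contributes $\asymp q^{z+\sum r_i(1-\alpha h_i/2)}$, where the sum runs over the geometric factors of $M$. The largest exponent that occurs is $e$. Together with Step 2, this proves the proposition. ∎

### 3.3. General linear algebraic groups

Let $H$ be a linear algebraic group over $K$ with Lie algebra $\mathfrak h$, and let $\xi\in\mathfrak h^*(k)$. Starting from $H_0=H$, define:

* $U_i$, the unipotent radical of $H_i$;
* $\Omega_i$, the $U_i$-orbit of $\xi|_{\mathfrak u_i}$;
* $H_{i+1}$, the stabilizer of $\Omega_i$ in $H_i$.

The groups $U_i$ increase. So after boundedly many steps the sequence becomes constant, equal to $(H_*,U_*,\Omega_*)$.

The stabilizer of $\xi|_{\mathfrak u_*}$ in $H_*$ maps onto $H_*/U_*$. By Mostow's theorem in characteristic zero, it has a Levi complement $R=R_\xi$. Thus $H_*=R\ltimes U_*$, and $R$ fixes $\xi|_{\mathfrak u_*}$. As explained in §3.1, these groups form finitely many families as $\xi$ varies.

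Let $[\xi]$ be the set of linear forms whose chain $(\Omega_i)$ is $H(k)$-conjugate to that of $\xi$. The forms with the same chain as $\xi$ are those whose restriction to $\mathfrak u_*$ lies in $\Omega_*$. The stabilizer of the chain is $H_*$. Hence
$$|[\xi]|=|H(k):H_*(k)|\,q^{\dim\Omega_*+\dim H/U_*}.$$
Put $\rho(\xi)=|H(k):H_*(k)|\,q^{\frac12\dim\Omega_*}$.

**Proposition 3.3.** *We have*
$$\zeta_{H(k)}(s)=\sum_{\xi\in\mathfrak h^*(k)}|[\xi]|^{-1}\rho(\xi)^{-s}\,\zeta_{R_\xi(k)}(s), \tag{5}$$
*and the summands are admissible. Moreover,*
$$\rho(\xi)^{-\alpha}\zeta_{R_\xi(k)}(\alpha)\ \asymp\sum_{\xi'\in[\xi]}q^{-(2+\alpha)b(\xi')}. \tag{6}$$
*If $\dim R_\xi>0$, then (6) remains true when the sum is restricted to those $\xi'$ that are fixed by a nontrivial torus of $H$.*

*Proof.* By Lang's theorem, $\Omega_i(k)$ is a single $U_i(k)$-orbit. For large $p$, the orbit method [Ka] attaches to it a character $\pi_i$ of $U_i(k)$ of degree $q^{\frac12\dim\Omega_i}$. The inertia group of $\pi_i$ in $H_i(k)$ is $H_{i+1}(k)$. The characters of $U_{i+1}(k)$ over $\pi_i$ correspond to the orbits that restrict to $\Omega_i$.

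Apply the Clifford correspondence at each step. This partitions $\operatorname{Irr}H(k)$ according to the classes $[\xi]$. The part indexed by $[\xi]$ is obtained bijectively, by induction, from the irreducible characters of $H_*(k)$ over $\pi_*$.

We claim that $\pi_*$ extends to $H_*(k)$. It suffices to extend it over each Sylow subgroup of $R(k)$ [Is, 11.31]. For primes other than $p$, this is the coprime extension theorem [Is, 8.16].

A Sylow $p$-subgroup is $V(k)$, where $V$ is the unipotent radical of a Borel subgroup of $R^\circ$. Extend $\xi|_{\mathfrak u_*}$ by zero on $\mathfrak v=\operatorname{Lie}V$. Since $R$ fixes $\xi|_{\mathfrak u_*}$, the space $\mathfrak v$ lies in the radical of the resulting alternating form. The corresponding character of $V(k)U_*(k)$ therefore lies over $\pi_*$ and has the same degree. This proves the claim.

Gallagher's theorem now gives (5). Admissibility follows from Proposition 3.2.

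For (6), take orthogonal complements in $\mathfrak h_i$ with respect to $\xi([\cdot,\cdot])$, and write $\operatorname{rad}$ for the radical of this form. Then
$$\mathfrak h_{i+1}=\mathfrak u_i+\mathfrak u_i^\perp,\qquad \mathfrak h_{i+1}^\perp=(\mathfrak u_i\cap\mathfrak u_i^\perp)+\operatorname{rad}\mathfrak h_i\subset\mathfrak h_{i+1}. \tag{7}$$
So passing from $\mathfrak h_i$ to $\mathfrak h_{i+1}$ lowers the rank by twice the codimension. Also $\mathfrak r\perp\mathfrak u_*$. With $\eta=\xi|_{\mathfrak r}$, we obtain
$$b(\xi)=b_0+b(\eta),\qquad b_0=\dim H/H_*+\tfrac12\dim\Omega_*.$$

Among the forms with a given restriction to $\mathfrak u_*$, the element $\eta$ is equidistributed in $\mathfrak r^*(k)$. Moreover $|[\xi]|\asymp q^{2b_0+\dim R}$ and $\rho(\xi)\asymp q^{b_0}$. So (6) follows from Proposition 3.2, even if only semisimple $\eta$ are retained.

Finally, (7) gives $\operatorname{rad}\mathfrak h\subset\operatorname{rad}\mathfrak h_*\subset\operatorname{rad}\mathfrak h+\mathfrak u_*$. Thus the Lie algebra of the stabilizer of $\xi$ maps onto the centralizer of $\eta$ in $\mathfrak r$. If $\eta$ is semisimple and $\dim R>0$, the identity component of this stabilizer is not unipotent, so it contains a nontrivial torus. ∎

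## 4. Proof of Theorem A

**Proposition 4.1.** *There are a finite Galois extension $K'/K$, finitely many class functions $\phi_j:\operatorname{Gal}(K'/K)\to\mathbb Q_{\ge0}$, not all zero, numbers $\nu_j\in\mathbb Q_{>0}$ and integers $l_j\ge1$ such that, for almost all $v$,*
$$\zeta_{G(O_v)}(s)=1+\sum_j\phi_j(\mathrm{Frob}_v)\,\nu_j^{\,s}\,q^{-1-l_j(s-\alpha)}+O(q^{-1-\varepsilon}). \tag{8}$$
*The estimate is uniform on compact subsets of a strip $|\operatorname{Re}s-\alpha|<\delta$.*

*Proof.* Choose $b$ attaining the maximum in (1), and choose $m\ge b$ as in Lemma 2.2. Let $H$ be the jet group, so that $H(k)=G(k[t]/t^m)$. The residue pairing identifies $\mathfrak h^*$ with $t^{-m}\mathfrak g^*[[t]]/\mathfrak g^*[[t]]$, and the two meanings of $b(\xi)$ agree.

*Passing to equal characteristic.* We first show that
$$\zeta_{G(O_v/\mathfrak p^m)}=\zeta_{H(k)}\quad\text{for almost all }v.$$
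By (5), Clifford theory and Lusztig's classification, $H(k)$ has boundedly many distinct character degrees $f_1,\dots,f_l$.

By Denef's formula, a fixed scheme of finite type has the same number of points over $O_v/\mathfrak p^m$ and over $k[t]/t^m$, for almost all $v$. So by (2), the two zeta functions agree at $0,2,\dots,4l$.

The sum $\sum_\chi\prod_i(\chi(1)^{-2}-f_i^{-2})^2$ is therefore the same for both groups, and hence is zero. So all degrees of $G(O_v/\mathfrak p^m)$ are among the $f_i$. Their multiplicities agree by Vandermonde inversion.

*The shape of the expansion.* In (5), the forms $\xi\in t^{-1}\mathfrak g^*$ are those vanishing on $\mathfrak u_0$. They contribute $\zeta_{G(k)}(s)$. The remaining forms contribute an admissible function $F(s)$. By (6) and (1),
$$F(\alpha)\asymp\sum_{\xi\notin t^{-1}\mathfrak g^*}q^{-(2+\alpha)b(\xi)}\ll q^{-1}. \tag{9}$$

Now apply Lemma 3.1 to $G(k)$. By (J) and (1), we have $e_L\le-1$ for every proper Levi subgroup $L$. Also $\alpha h/2>1$. So items 2 and 3 contribute $O(q^{-1-\varepsilon})$.

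The dual groups are reductions of a single quasi-split $K$-group $G^*$. Hence the contribution of item 1 is a sum over a definable subset of $G^*(k)$, with tame weights and degrees. It is admissible, and it is $O(q^{-1})$ at $\alpha$.

Lemma 2.2 and Ax's theorem now give (8). The $l_j$ are positive because all nontrivial degrees are $\gg q$.

*Nonvanishing.* Let $W$ be a geometric component of $X_b$ of dimension $(2+\alpha)b-1$. If $W\not\subset t^{-1}\mathfrak g^*$, then the sum in (9) is $\asymp q^{-1}$ whenever $v$ splits completely in a field of definition of $W$.

Otherwise, (J) gives a Levi subgroup $L$ with $-1\le\dim Z(L)-\alpha b$ and $b\ge b_L$. The case $L=G$ is impossible. Indeed, a nonzero nilpotent orbit has dimension at least $2h^\vee-2\ge h$, where $h^\vee$ is the dual Coxeter number, and $\alpha h/2>1$. So $L$ is proper and $e_L=-1$. Item 1 then contributes $\asymp q^{-1}$ whenever $G$ splits at $v$.

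In both cases, some $\phi_j$ is nonzero at the identity. ∎

### The Euler product

The congruence subgroup property implies superrigidity, and hence
$$\zeta_\Gamma=\zeta_{G(\mathbb C)}^{[K:\mathbb Q]}\,\zeta_{\widehat\Gamma}$$
by [LL, §§2–4]. The first factor has abscissa $2/h<\alpha$ [LL, Theorem 5.1].

Choose an open normal subgroup of $\widehat\Gamma$ that meets the congruence kernel trivially. By strong approximation, for a large finite set $S'$ it contains a copy of $\prod_{v\notin S'}G(O_v)$. This copy is normal in $\widehat\Gamma$ and maps isomorphically onto the corresponding quotient of $\widehat\Gamma$. Therefore
$$\widehat\Gamma=\Lambda\times\prod_{v\notin S'}G(O_v),$$
where $\Lambda$ is commensurable with $\prod_{v\in S'\setminus S}G(O_v)$. By §2, the abscissa of $\Lambda$ is at most $\lambda<\alpha$.

Let $\Sigma_v(s)$ be the sum over $j$ in (8). After shrinking the strip, the product $\prod_v\zeta_{G(O_v)}(s)e^{-\Sigma_v(s)}$ converges normally on it and is positive at $\alpha$.

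Artin $L$-functions have no zeros or poles on $\operatorname{Re}z\ge1$, apart from the pole at $1$ caused by the trivial character. Let $c_j$ be the mean of $\phi_j$. Then
$$\sum_v\phi_j(\mathrm{Frob}_v)q^{-z}+c_j\log(z-1)$$
extends holomorphically to a neighbourhood of $\operatorname{Re}z\ge1$.

Substituting $z=1+l_j(s-\alpha)$ gives $\zeta_\Gamma=A(s)(s-\alpha)^{-B(s)}$, with $B(s)=\sum c_j\nu_j^s$ and with $A$ as stated. Since $\beta=B(\alpha)>0$, the abscissa is $\alpha$.

### The Tauberian argument

Because the exponent varies with $s$, we give a direct proof in the style of Wiener, Ikehara and Delange. For large $y$, define a positive measure on $\mathbb R$ by
$$\mu_y=y^{1-\beta}\sum_jr_j(\Gamma)\,j^{-\alpha-1/y}\,\delta_{y-\log j}.$$
Let $\varphi(w)=\frac1{2\pi}\int\widehat\varphi(u)e^{iuw}du$, with $\widehat\varphi\in C_c^\infty(\mathbb R)$. Put $E(z)=A(\alpha+z)z^{\beta-B(\alpha+z)}$. Then
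$$\int\varphi\,d\mu_y=\frac1{2\pi}\int g_y(u)e^{iu}du,\qquad g_y(u)=(1+iu)^{-\beta}\,\widehat\varphi(u/y)\,E\Big(\frac{1+iu}y\Big).$$

On bounded subsets of $\operatorname{Re}z>0$, the functions $E(z)$ and $zE'(z)$ are bounded. As $z\to0$, they tend to $A(\alpha)$ and $0$ respectively. Hence $g_y'(u)=O(|1+iu|^{-\beta-1})$ uniformly in $y$, and $g_y'$ converges pointwise to the derivative of $A(\alpha)\widehat\varphi(0)(1+iu)^{-\beta}$.

Integration by parts, dominated convergence and Hankel's formula give
$$\int\varphi\,d\mu_y\longrightarrow \frac{C}{e}\int\varphi(w)\,dw,\qquad C=A(\alpha)\Big/\int_0^\infty w^{\beta-1}e^{-w}dw.$$

Choose $\varphi\ge0$ positive on $[0,1]$, and apply this limit to all the functions $\varphi(w)e^{i\tau w}$ with $\tau\in\mathbb R$. By Lévy's continuity theorem, $\varphi\mu_y\to(C/e)\varphi\,dw$ weakly. Thus for each fixed $0<\eta\le1$,
$$\sum_{e^{y-\eta}<j\le e^y}r_j(\Gamma)j^{-\alpha}\sim C\eta\,y^{\beta-1}.$$
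Summing over consecutive intervals and then letting $\eta\to0$ gives
$$N_\Gamma(x)\sim\frac C\alpha\,x^\alpha(\log x)^{\beta-1}.$$
This proves Theorem A. ∎

## 5. Proof of Theorem C

From now on $G=\mathrm{SL}_n$ and $d=n^2-1$. We identify $\mathfrak g^*$ with $\mathfrak{sl}_n$ by the trace form, and we compute dimensions over $\mathbb C$.

Over a valued field, write $\deg=-\operatorname{ord}$. For a matrix $M$, let $\ell(M)$ be the largest degree of a minor, including the empty minor. It is the normalized length of $(M\mathcal O^N+\mathcal O^N)/\mathcal O^N$, where $\mathcal O$ is the valuation ring. So $\ell$ is subadditive and invariant under $\mathrm{GL}_N(\mathcal O)$. For a block triangular matrix, $\ell$ is at least the sum of its values on the diagonal blocks.

We have $2b(X)=\ell(\operatorname{ad}X)$, and we use this to define $b$ on $\mathfrak{gl}_n$. Over a finite extension, any matrix $X'$ can be triangularized by an integrally invertible matrix. If its eigenvalues are $\gamma_j$, it follows that
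$$\ell(Z\mapsto XZ-ZX')\ \ge\ \sum_j\ell(X-\gamma_j). \tag{10}$$

The adjoint map of a nonscalar complex matrix has rank at least $2(n-1)$. Applying this to the leading coefficient of a traceless $X$ gives
$$b(X)\ge(n-1)\cdot(\text{pole order of }X). \tag{11}$$

### Lower bounds

The construction is in the spirit of [LL, §8]. Put $n'=\lfloor n/2\rfloor$. Using blocks of sizes $n'$ and $n-n'$, let $\mathfrak l$ be the lattice of traceless matrices
$$\begin{pmatrix}*&t^{-1}*\\ t\,*&*\end{pmatrix},$$
where the starred entries lie in $\mathbb C[[t]]$.

The space $t^{-2}\mathfrak l/\mathfrak g[[t]]$ has dimension $2d$. For $X$ in this space, $t\mathfrak l$ is an isotropic subspace of codimension $d$ in $\mathfrak g[[t]]$. Hence $b(X)\le d$.

For generic such $X$, the coefficient of $t^{-3}$ has image $\mathbb C^{n'}$. So the set of $\mathrm{SL}_n(\mathbb C)$-conjugates of these $X$ maps onto the Grassmannian, with fibres of dimension at least $2d$. Therefore $\dim X_b\ge2d+\lfloor n^2/4\rfloor$ for some $1\le b\le d$. By (1), this gives the lower bound for $\alpha_n$.

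Over $\mathbb Q_p$, replace $t$ by $p^j$ and use the Grassmannian over $\mathbb Z/p^j$. This gives a set of measure $\gg p^{j(2d+\lfloor n^2/4\rfloor)}$ on which $P\ll p^{jd}$. So $I_p(\sigma)$ diverges for $\sigma<\lfloor n^2/4\rfloor/d$.

### Upper bounds

By §2 and (11), it suffices to prove $\lambda\le\frac12+\frac1n$. Fix a geometric component of a boundary divisor $E_i$, and write $a=a_i$ and $b=b_i$. We must show that
$$a\le\Big(\frac52+\frac1n\Big)b. \tag{12}$$

Use the valuation of this component on the function field of $\mathfrak g$. For a top differential form $\omega$, put $\deg\omega=-\operatorname{ord}\omega-1$. Thus $\deg dX=a$ for the generic traceless matrix $X$.

By the Hurwitz formula, $\deg\omega$ is unchanged in a finite extension, if degrees are divided by the ramification index. Logarithmic forms have at most simple poles, so
$$\deg(df_1\wedge\dots\wedge df_d)\le\sum_j\deg f_j. \tag{13}$$

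Adjoin the eigenvalues $\gamma_1,\dots,\gamma_n$ of $X$. The associated invariant flag is an integral point of the flag variety. After permuting coordinates, its reduction lies in the big cell. Then $X=uYu^{-1}$, where $u$ is lower unitriangular with integral entries and $Y$ is upper triangular with diagonal $\gamma$. We have $\ell(\operatorname{ad}Y)=2b$. The usual Jacobian computation gives
$$dX=\pm\Delta\,du\wedge d\gamma\wedge\bigwedge_{i<j}dY_{ij},\qquad \Delta=\prod_{i<j}(\gamma_i-\gamma_j).$$

*The eigenvalues.* Up to sign, $\Delta^2$ is a coefficient of the characteristic polynomial of $\operatorname{ad}Y$. So $\deg\Delta\le b$. By averaging, some index $j$ satisfies $\sum_{i\ne j}\deg(\gamma_i-\gamma_j)\le2b/n$. We use these differences as coordinates for $\gamma$.

*The entries above the diagonal.* By (10), some eigenvalue $z$ satisfies $\ell(Y-z)\le2b/n$. For $i<j$, let $f_{ij}$ be the minor of $Y-z$ with rows $1,\dots,i$ and columns $j-i+1,\dots,j$. Put $f_{0j}=1$ and $f_i=f_{in}$. Then
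$$\deg f_i\le 2b/n. \tag{14}$$

Apart from $\gamma$, the minor $f_{ij}$ involves only entries $Y_{i'j'}$ with $i'\le i$ and $j'\le j$. Also $\partial f_{ij}/\partial Y_{ij}=f_{i-1,j-1}$. The Jacobian is therefore triangular, and the product telescopes:
$$d\gamma\wedge\bigwedge_{i<j}dY_{ij}=\pm f_1\cdots f_{n-1}\ d\gamma\wedge\bigwedge_{i<j}\frac{df_{ij}}{f_{ij}}.$$
Now (13) gives
$$a\le b+\frac{2b}n+\sum_{i=1}^{n-1}\deg f_i. \tag{15}$$

*A Pfaffian identity.* For $i\le n/2$, the function $f_i$ is the upper right $i\times i$ minor of $Y$, and it does not involve the diagonal. Let $\mathfrak n^-$ be the algebra of strictly lower triangular matrices. Let $\mathfrak s$ be spanned by $\mathfrak n^-$ and the matrix units $E_{ii}$ with $i\le n/2$. We claim that
$$\operatorname{Pf}\big(\operatorname{tr}(Y[\cdot,\cdot])|_{\mathfrak s}\big)=\pm f_{n/2}\prod_{i<n/2}f_i^2, \tag{16}$$
where $f_{n/2}=1$ if $n$ is odd.

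Both sides depend only on the linear form that $Y$ defines on $\mathfrak n^-$. Both are invariant under the lower unitriangular group.

Put $i'=n+1-i$, and evaluate at $Y=\sum_{i\le n/2}y_iE_{ii'}$ with all $y_i\neq0$. The form pairs $E_{i'j}$ with $E_{ji}$ for $i<j<i'$, and it pairs $E_{i'i}$ with $E_{ii}$. In each case the value is $\pm y_i$, and there are no other nonzero pairings. So the Pfaffian is $\pm\prod y_i^{n-2i+1}$. Since $f_i=\pm y_1\cdots y_i$, identity (16) holds at these points.

The same computation shows that the radical on $\mathfrak n^-$ is spanned by the $E_{i'i}$. So these antidiagonal forms are transverse to the coadjoint orbits, and their conjugates are dense. This proves (16).

The square of (16) is a minor of the matrix of $\operatorname{tr}(Y[\cdot,\cdot])$. Hence
$$\sum_{i<n/2}\deg f_i+\tfrac12\deg f_{n/2}\le\frac b2.$$
The remaining terms of the sum in (15) have total weight $(n-1)/2$, and we bound them by (14). Thus
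$$a\le b+\frac{2b}n+\frac b2+\frac{n-1}2\cdot\frac{2b}n,$$
which is (12). ∎

## 6. Proof of Theorem B

Call $n$ a *record* if $\sqrt j\,\alpha_j\le\sqrt n\,\alpha_n$ for all $2\le j\le n$. Write $X_b^{(n)}$ for the variety $X_b$ of $\mathrm{SL}_n$.

**Lemma 6.1.** *The records have positive lower density.*

*Proof.* Let $n\ge3$. Choose $b$ and a component $W\subset X_b^{(n)}$ of dimension $(2+\alpha_n)b-1$. Choose a transcendence basis of its function field from among the Laurent coefficients of the matrix entries.

For some $i$, at most a fraction $2/n$ of this basis comes from row $i$ or column $i$. Deleting that row and column maps $W$ onto a set of dimension at least $(1-2/n)\dim W$. The deletion does not increase $b$, because it replaces $\operatorname{ad}X$ by a submatrix. By (11), removing the trace loses at most $b/(n-1)$ further dimensions. Therefore
$$\Big(1-\frac2n\Big)\big((2+\alpha_n)b-1\big)\le(2+\alpha_{n-1})b-1+\frac b{n-1}.$$

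The $\alpha_n$ are bounded by Theorem C, so $\alpha_n\le\alpha_{n-1}+O(1/n)$. Hence $u_n=\sqrt n\,\alpha_n$ satisfies $u_n-u_{n-1}\le Cn^{-1/2}$ for some constant $C$.

The running maximum of $u_n$ increases only at records. If there are $j$ records up to $N$, it follows that
$$\sqrt N/4\le u_N\le u_2+2C\sqrt j.$$
So $j\gg N$. ∎

Call $X$ *decomposable* if it is conjugate under $\mathrm{SL}_n(\mathbb C[[t]])$, modulo $\mathfrak g[[t]]$, to a block diagonal matrix $X_1\oplus X_2$ with two nonempty blocks.

Tori and semisimple elements of the jet group are conjugate into the constant diagonal torus. So three conditions are equivalent: $X$ is decomposable; $X$ is fixed by a nontrivial torus; $X$ is fixed by a nonscalar semisimple element.

**Lemma 6.2.** *Let $n\ge50$ be a record, and let $b\ge1$. The decomposable elements of $X_b^{(n)}$ form a set of dimension less than $(2+\alpha_n)b-1$.*

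*Proof.* Consider $X=X_1\oplus X_2$ with block sizes $n_1$ and $n_2$. Write $X_i=Y_i+z_i$, with $Y_i$ traceless and $z_i$ scalar. Then $X$ is determined by $Y_1$, $Y_2$ and $z=z_1-z_2$.

Put $b_i=b(Y_i)$ and $\kappa=\ell(Z\mapsto X_1Z-ZX_2)$, so that $b=b_1+b_2+\kappa$. For any scalar $\gamma$, subadditivity gives $2b_1\le2n_1\ell(X_1-\gamma)$. Together with (10) and symmetry, this gives
$$b_1\le\frac{n_1}{n_2}\kappa,\qquad b_2\le\frac{n_2}{n_1}\kappa. \tag{17}$$
In particular $\kappa>0$.

Fix the $n_i$, the $b_i$ and $\kappa$; there are finitely many choices. Let $W$ be the set of conjugates of the corresponding matrices $X$.

For given $Y_1$ and $Y_2$, any two possible values $z,z'$ satisfy $n_1n_2\deg(z-z')\le2\kappa$, again by subadditivity. So $z$ varies in dimension at most $2\kappa/(n_1n_2)$.

Each orbit in $W$ has dimension $2b$. It meets the block diagonal locus in a union of orbits of the two smaller jet groups, each of dimension $2b_1+2b_2$. Hence
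$$\dim W-2b\le\sum_{i=1,2}\big(\dim X_{b_i}^{(n_i)}-2b_i\big)+\frac{2\kappa}{n_1n_2}.$$
If some $b_i$ is positive, then (1) gives
$$\dim W-2b+1\le\alpha_{n_1}b_1+\alpha_{n_2}b_2+\frac{2\kappa}{n_1n_2}, \tag{18}$$
where terms with $b_i=0$ are omitted. If $b_1=b_2=0$, then $\kappa=n_1n_2\deg z$, and $z$ varies in dimension $\deg z\ge1$. So (18) holds in this case too.

Put $x_i=n_i/n$. Since $n$ is a record, (17) gives
$$\alpha_{n_i}b_i\le\frac{\alpha_nb_i}{\sqrt{x_i}}\le\alpha_n\Big(b_i+\frac{\sqrt{x_i}}{1+\sqrt{x_i}}\,\kappa\Big).$$
By concavity, the two coefficients of $\kappa$ sum to at most $2(\sqrt2-1)<0.83$. So the right side of (18) is at most
$$\alpha_nb-\kappa\Big(0.17\,\alpha_n-\frac2{n-1}\Big).$$
This is less than $\alpha_nb$, because $\alpha_n>1/4$ and $n\ge50$. ∎

*Proof of Theorem B.* Let $n\ge50$ be a record that is not a perfect power. By Lemma 6.1, such $n$ have positive lower density. We identify the leading terms in (8), using the jet group $H$ from the proof of Proposition 4.1.

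Semisimple elements of $t^{-1}\mathfrak g$ are decomposable. So Lemma 6.2 gives $e_L<-1$ for all proper Levi subgroups $L$, and hence $\zeta_{G(\mathbb F_p)}(s)=1+O(p^{-1-\varepsilon})$ near $\operatorname{Re}s=\alpha$.

By Lemma 6.2 and the last assertion of Proposition 3.3, the forms $\xi\notin t^{-1}\mathfrak g^*$ with $\dim R_\xi>0$ also contribute $O(p^{-1-\varepsilon})$ to (5). So all leading terms come from forms $\xi$ with $R_\xi$ finite.

For these, we claim that $R_\xi$ is the centre $\mu_n$. It suffices to check this in characteristic zero. By averaging, $\xi|_{\mathfrak u_*}$ has an $R_\xi$-invariant extension $\xi'$ to $\mathfrak h$. It has the same chain as $\xi$. So its stabilizer lies in $H_*$ and contains no nontrivial torus. Thus $\xi'$ is indecomposable, and every element of $R_\xi$ is scalar. Conversely, $\mu_n$ is a finite central subgroup of $H_*$, so it lies in $R_\xi$. This proves the claim.

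Put $g=\gcd(n,p-1)=|\mu_n(\mathbb F_p)|$. Since $H_*=\mu_n\times U_*$, up to factors $1+O(p^{-1})$ we have
$$|[\xi]|=g^{-1}p^{2b(\xi)},\qquad\rho(\xi)=g^{-1}p^{b(\xi)},\qquad\zeta_{R_\xi(\mathbb F_p)}(s)=g.$$
The summand in (5) is therefore $g^{2+s}p^{-(2+s)b(\xi)}(1+O(p^{-1}))$. Consequently
$$B(s)=\sum_{g\mid n}c_g\,g^{2+s},\qquad c_g\in\mathbb Q_{\ge0}.$$

The proof of Proposition 4.1 shows that the leading term is nonzero for primes that split completely in a suitable number field. We may take this field to contain the $n$-th roots of unity. Hence $c_n>0$, and $B$ is not constant.

Continuing $A(s)(s-\alpha)^{-B(s)}$ once around $\alpha$ multiplies it by $e^{-2\pi iB(s)}$. This factor is not identically $1$, and $A(\alpha)\ne0$. So $\zeta_\Gamma$ has no meromorphic continuation to a neighbourhood of $\alpha$.

Finally, $\alpha$ is rational, and $0<\alpha<1$ by Theorem C. Since $n$ is not a perfect power, $n^\alpha$ is irrational. Choose an automorphism of $\overline{\mathbb Q}$ that moves $n^\alpha$. It multiplies each term of $\beta=\sum c_gg^{2+\alpha}$ by a root of unity, and for $g=n$ that root is not $1$. So it strictly decreases the real part of $\beta$. Therefore $\beta$ is irrational. ∎
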